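\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Lc}{L^2_{\mathrm{cyl}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Scattering for the $L^2$-critical gZK equation in 3D]{Global well-posedness and scattering in $L^2$ for the defocusing $L^2$-critical Zakharov--Kuznetsov equation in dimension 3 with cylindrical symmetry}
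\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Zakharov--Kuznetsov equation, critical regularity, scattering, Morawetz estimate}
\subjclass{Primary: 35Q53. Secondary: 35B40, 35P25}

\begin{abstract}
We prove that the defocusing $L^2$-critical generalized Zakharov--Kuznetsov equation on $\R^3$ is globally well-posed and scatters for all $L^2$ data that are radial in the two transverse variables, with no restriction on their size. In the same class, the focusing equation is locally well-posed and its small solutions scatter. The proof rests on an endpoint Strichartz estimate for cylindrically symmetric functions, on a nonlocal Morawetz multiplier for radial functions in the plane, and on a weak limit argument which reduces the remaining dynamics to the mass-critical Schr\"odinger equation.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the initial value problem (IVP)
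\begin{equation}\label{gzk}
\begin{cases}
\partial_t u+\partial_x\Delta u=\mu\,\partial_x F(u),\qquad F(u)=|u|^{4/3}u,\\
u(0)=u_0,
\end{cases}
\end{equation}
for a real function $u(t,x,y)$, with $x\in\R$ and $y\in\R^2$. The equation is focusing if $\mu=-1$ and defocusing if $\mu=1$.

It belongs to the family of generalized Zakharov--Kuznetsov equations. The quadratic member of the family was introduced in \cite{ZK} to describe ion-acoustic waves in a magnetized plasma, and was derived rigorously in \cite{LLS}. Formally, \eqref{gzk} conserves the mass and the energy,
\[
\int_{\R^3}u^2\qquad\text{and}\qquad\int_{\R^3}\Big(|\nabla u|^2+\frac{3\mu}{5}|u|^{10/3}\Big).
\]
The scaling $u\mapsto\lambda^{3/2}u(\lambda^3t,\lambda x,\lambda y)$ preserves both the equation and the mass. One would therefore like to solve \eqref{gzk} in $L^2$ and to describe the solutions for large times.

In dimension one the corresponding model is the quintic Korteweg--de Vries equation. Kenig, Ponce and Vega \cite{KPV} solved it locally in $L^2$, and globally for small data. Killip, Kwon, Shao and Visan \cite{KKSV} reduced the large data problem to almost periodic solutions, and Dodson \cite{D2} proved that all defocusing solutions scatter.

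Less is known in higher dimensions. For the $L^2$-critical equation in the plane, Kinoshita \cite{Kin} showed that contraction methods reach $H^{1/4}$ and no further. Correia and Kinoshita \cite{CoK} obtained small data scattering in a critical space that is not $L^2$. Herr and Kinoshita \cite{HK} proved that small $L^2$ solutions of the quadratic equation on $\R^4$ scatter if they are radial in the transverse variables.

The three-dimensional problem was first studied by Linares and Ramos \cite{LR}, for $\mu=-1$. They proved local well-posedness in $H^s$ for $3/4<s<1$, a weaker form of it for $1\le s<2$, and global existence in $H^1$ below the mass of the ground state. Klein, Roudenko and Stoilov have studied the focusing dynamics numerically, with cylindrical symmetry \cite{KRS1} and without it \cite{KRS2}. In \cite{KRS2} they cite \cite{LR} as the available Cauchy theory and ask for a complete one. We know of no earlier well-posedness result for \eqref{gzk} at the critical regularity, and of no large data scattering theorem for an $L^2$-critical Zakharov--Kuznetsov equation.

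Let $\Lc$ be the space of functions in $L^2(\R^3)$ that depend only on $x$ and $|y|$, and let $U(t)=e^{-t\partial_x\Delta}$. For an interval $I$ we use the scale invariant norm
\[
\|u\|_{X(I)}^2=\int_I\int_\R\|u(t,x+h,y)-u(t,x,y)\|_{L^6(\R^3)}^2\frac{\dd h}{h^2}\dd t,
\]
which measures half a derivative in $x$. A \emph{solution} on $I$ is a real function $u\in C(I;\Lc)$ that lies in $X(J)$ for every compact $J\subset I$ and satisfies \eqref{gzk} in the sense of distributions. It \emph{scatters} as $t\to\pm\infty$ if $U(-t)u(t)$ has a limit $u_\pm$ in $L^2$. We begin with the local theory, which holds for both signs.

\begin{theorem}\label{thm local}
Let $\mu=\pm1$ and let $u_0\in\Lc$ be real. Then \eqref{gzk} has a unique maximal solution $u$, defined on an open interval $(T_-,T_+)\ni0$, and its mass is constant. Moreover:
\begin{enumerate}
\item[(i)] for each compact $J\subset(T_-,T_+)$, the data-to-solution map is Lipschitz from a neighbourhood of $u_0$ into $C(J;\Lc)\cap X(J)$;
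\item[(ii)] if $\|u\|_{X([0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters as $t\to\infty$, and similarly for negative times;
\item[(iii)] if $\|u_0\|_2$ is small enough, then $u$ is global and scatters in both directions.
\end{enumerate}
\end{theorem}

The symmetry gives an $L^2_tL^6$ Strichartz estimate that gains half a derivative. This gain and its dual recover the derivative in the nonlinearity, and the fractional power can then be handled by finite differences.

Our main result removes the smallness assumption in the defocusing case.

\begin{theorem}\label{thm global}
Let $\mu=1$. For every real $u_0\in\Lc$ the solution of \eqref{gzk} is global and scatters in both directions. There is a nondecreasing function $C:[0,\infty)\to[0,\infty)$ such that
\[
\|u\|_{X(\R)}\le C(\|u_0\|_2).
\]
The maps $u_0\mapsto u_\pm$ are bijections of the real space $\Lc$, and they are bi-Lipschitz on bounded sets.
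\end{theorem}

The proof has two parts. The first is a Morawetz estimate in the transverse variables, based on a functional $\la\cA u,\partial_x^{-1}u\ra$. Functionals of this shape appear in the transverse virial identity for the Kadomtsev--Petviashvili equation \cite{TF}. Scale invariance suggests the Lin--Strauss multiplier $\cA=\partial_r+\frac1{2r}$, where $r=|y|$ \cite{LS}. In two variables, however, its commutator with the Laplacian is not positive. We add to it an explicit integral operator of the same homogeneity, chosen so that the linear and the nonlinear contributions both have the right sign (Lemma \ref{lem A}). As a consequence, a solution with a very large space-time norm must concentrate, on most of its lifespan, on wave packets that oscillate rapidly in $x$.

The second part excludes this behaviour. Such packets follow the mass-critical Schr\"odinger equation, as was shown for the Korteweg--de Vries equation by Tao \cite{Tao} and in \cite{KKSV}, and that equation scatters by a theorem of Dodson \cite{D1}. We extract packets in the spirit of Bourgain \cite{B} and Merle--Vega \cite{MV}, pass to weak limits, and conclude with Bessel's inequality. No minimal counterexample is needed.

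\begin{remark}
The solutions of \cite{LR} have $s>3/4$ derivatives in $L^4_{t,x,y}$, so they lie in $X([0,T])$ by Bernstein's inequality. For symmetric data they therefore coincide with ours.
\end{remark}

\begin{remark}
The estimate $\|U(t)f\|_{X(\R)}\lesssim\|f\|_2$ is false without symmetry. The Hessian of $\xi(\xi^2+|\eta|^2)$ degenerates on the cone $|\eta|^2=3\xi^2$, and a frequency box of size $\delta\times\delta^{3/2}\times\delta^{3/2}$ there makes the ratio of the two sides $\gtrsim\delta^{-1/6}$. We do not treat general $L^2$ data. We also leave open whether focusing solutions scatter up to the mass of the ground state.
\end{remark}

\subsection*{Organization}
Section 2 introduces the function spaces and proves the linear estimates. Theorem \ref{thm local} is proved in Section 3, the Morawetz estimate in Section 4, and Theorem \ref{thm global} in Section 5.

\section{Preliminaries}

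\subsection{Notation and basic definitions}
We write $z=(x,y)$ and $r=|y|$, with dual variables $\zeta=(\xi,\eta)$ and $\rho=|\eta|$. Put $L=\partial_t+\partial_x\Delta$ and $\Omega=\xi|\zeta|^2$, so that $U(t)$ has symbol $e^{it\Omega}$. Functions are radial in $y$, and may be complex in the linear estimates. We abbreviate $L^q(I;L^p(\R^3))$ to $L^qL^p$. Also $\tau_hf=f(x+h,y)$ and $\delta_h=\tau_h-1$.

The letters $A,B,N,R,\Lambda$ denote elements of $2^{\Z}$, and $[A,B]=\min(A/B,B/A)$. Fix a smooth nonincreasing $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\varphi(s)=\chi(s)-\chi(2s)$. The operators $P_A$, $Q_B$, $D_N$ have symbols $\varphi(|\xi|/A)$, $\varphi(\rho/B)$, $\varphi(|\zeta|/N)$. Replacing $\varphi$ by $\chi$ defines $Q_{\le B}$ and $D_{\le N}$, and $\tilde P_A=P_{A/2}+P_A+P_{2A}$. For $\Lambda\ge8$ let
\[
\Pi_\Lambda=\sum_AP_A(1-Q_{\le\Lambda A}).
\]
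Its symbol is $0$ for $\rho\le\Lambda|\xi|/2$ and $1$ for $\rho\ge4\Lambda|\xi|$.

For uniformly locally integrable $f$, the description of Besov norms by differences gives
\begin{equation}\label{besov}
\sup_h\frac{\|\delta_hf\|_p^2}{|h|}\lesssim\sum_AA\|P_Af\|_p^2\sim\int_\R\|\delta_hf\|_p^2\frac{\dd h}{h^2}.
\end{equation}
The same holds with $Q_B$, differences in $y$, and the measure $|h|^{-3}\dd h$ on $\R^2$. If $f\in L^2$ and the middle term for $p=6$ equals $b^2$, then $\|f\|_{L^{5/2}}\lesssim\|f\|_2^{7/10}b^{3/10}$ on every unit cube. Indeed, on such a cube $\|P_Af\|_{L^2}\lesssim\min(1,A^{1/2})\|f\|_2$, and we interpolate and sum in $A$. In particular $F(u)$ is locally integrable when $u\in L^\infty L^2\cap X$.

By \eqref{besov}, $\|w\|_X^2\sim\sum_AA\|P_Aw\|^2_{L^2L^6}$. We define
\[
\|H\|_{X^*}^2=\sum_AA^{-1}\|P_AH\|_{L^2L^{6/5}}^2,\qquad
\|w\|_S=\|w\|_{L^\infty L^2}+\|Lw\|_{X^*},
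\]
and let $S(I)$ be the Banach space of all $w\in C(I;\Lc)$ with $\|w\|_S<\infty$. Smallness will be measured by
\[
\|w\|_{Y_\kappa}^4=\sum_NN\|r^{\kappa/4}D_Nw\|^4_{L^4L^{3+\kappa}}\quad(\kappa=0,1),\qquad
\|w\|_Y=\|(1-\Pi_8)w\|_{Y_0}+\|\Pi_8w\|_{Y_1}.
\]
These norms are invariant under dyadic scaling and under translations in $t$ and $x$. The quantities $\|\cdot\|_X^2$, $\|\cdot\|_{X^*}^2$ and $\|\cdot\|_{Y_\kappa}^4$ are integrals in time, so they are additive over intervals. The operators $D_N$ and $\Pi_\Lambda$ are uniformly bounded on $S$.

\subsection{Linear Estimates}
Let $m=a(|\xi|/A)\,b(\rho/B)$ with fixed $a,b\in C_c^\infty(0,\infty)$, and set
\[
V=B^2\min(A,B),\qquad T=(AB^2)^{-1},\qquad
\lambda_{A,B}=V^{1/3}T^{1/2}=A^{-1/2}\min(1,A/B)^{1/3}.
\]

\begin{lemma}\label{lem kernel}
We have
\begin{equation}\label{disp1}
|m(D)U(t)f(z)|\lesssim V|t/T|^{-5/6}\la Br\ra^{-1/2}\int\la Br'\ra^{-1/2}|f(z')|\dd z'.
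\end{equation}
If $m_0(\xi,\rho)$ is smooth and supported in $\{|\zeta|\sim1,\ \rho\ge3|\xi|\}$, then
\begin{equation}\label{disp2}
|m_0(D/N)U(t)f(z)|\lesssim(N|t|)^{-1}r^{-1/2}\int(r')^{-1/2}|f(z')|\dd z'.
\end{equation}
\end{lemma}

\begin{proof}
On symmetric functions, the kernel of $m(D)U(t)$ is a constant times
\[
\iint e^{i((x-x')\xi+t\Omega)}J_0(r\rho)J_0(r'\rho)\,m\,\rho\dd\rho\dd\xi.
\]
Write $J_0(s)=\re(e^{is}h(s))$ with $|s^jh^{(j)}(s)|\lesssim_j\la s\ra^{-1/2}$. The kernel is then $B\la Br\ra^{-1/2}\la Br'\ra^{-1/2}$ times a sum of four integrals
\[
k=\iint e^{i(x_1\xi+x_2\rho+t\Omega)}\tilde m\dd\rho\dd\xi,
\]
where the $\tilde m$ are bump functions uniformly adapted to $|\xi|\sim A$, $\rho\sim B$. We may assume $\xi>0$. We must show $|k|\lesssim B\min(A,B)|t/T|^{-5/6}$.

As in \cite{GH}, put $\alpha_\pm=\xi\pm\rho/\sqrt3$, so that $2\Omega=\alpha_+^3+\alpha_-^3$. Recall the Airy bounds $|\int e^{i(x\alpha+t\alpha^3)}|\alpha|^\sigma\dd\alpha|\lesssim|t|^{-(1+\sigma)/3}$ for $\sigma\in\{0,\frac12\}$. With $N=\max(A,B)$, the function $N^{1/2}\alpha_+^{-1/2}\tilde m$ is again an adapted bump, so its Fourier transform is bounded in $L^1$. Hence $|k|\lesssim N^{-1/2}|t|^{-5/6}$, which settles the case $A\sim B$.

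If $A\gg B$ or $B\gg A$, then also $|\alpha_-|\sim N$, and
\[
|k|\lesssim(N|t|)^{-1}=B\min(A,B)|t/T|^{-1}.
\]
This suffices for $|t|\ge T$. For $|t|\le T$ we use $|k|\lesssim AB$ if $B\gg A$. If $A\gg B$ we use van der Corput's lemma in $\xi$, which gives $|k|\lesssim B(A|t|)^{-1/2}=B^2|t/T|^{-1/2}$.

In \eqref{disp2} both $|\alpha_\pm|\sim N$ on the support, so $|k|\lesssim(N|t|)^{-1}$ in the same way.
\end{proof}

\begin{proposition}[Endpoint Strichartz estimate]\label{prop endpoint}
For $R\ge1$ let $1_R$ be the indicator of $\{R\le\la Br\ra<2R\}$. Then
\begin{align}
\|1_R\,m(D)U(t)f\|_{L^2L^6}&\lesssim\lambda_{A,B}R^{-1/9}\|f\|_2,\label{shell}\\
\Big\|\int_{t'<t}m(D)U(t-t')H(t')\dd t'\Big\|_{L^2L^6}&\lesssim\lambda_{A,B}^2\|H\|_{L^2L^{6/5}}.\label{ret}
\end{align}
The second bound also holds for the integral over $t'>t$.
\end{proposition}

\begin{proof}
Measure $t$, $x$, $y$ in units of $T$, $1/\min(A,B)$, $1/B$. Then \eqref{disp1} holds with $V=T=B=1$, and we need the two bounds with $\lambda_{A,B}$ replaced by $1$. Interpolation with the $L^2$ bound gives
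\begin{equation}\label{interp}
\|1_R\,m(D)U(t)1_{R'}\|_{L^{6/5}\to L^6}\lesssim(RR')^{-1/3}|t|^{-5/9}.
\end{equation}
For fixed $\xi$, the evolution in $y$ is a Schr\"odinger flow with speed $\sim1$. If $|t|\ge C\max(R,R')$, nonstationary phase bounds the $L^2$ operator norm by $|t|^{-10}$. In that range \eqref{interp} therefore holds with an extra factor $|t|^{-3}$.

For $R=R'$ the resulting bound has integral $O(R^{-2/9})$ in $t$. The $TT^*$ argument and Young's inequality give \eqref{shell}. Using the Hardy--Littlewood--Sobolev inequality instead gives
\begin{equation}\label{185}
\|1_R\,m(D)U(t)f\|_{L^{18/5}L^6}\lesssim R^{-1/3}\|f\|_2.
\end{equation}

For \eqref{ret} it suffices to bound the operator localized by $1_R$ and $1_{R'}$ by $(RR')^{-1/9}$. The argument is the same for $t'<t$ and $t'>t$, so by duality we may assume $R\ge R'$. Divide time into intervals of length $CR$. Pairs of nonadjacent intervals contribute $O((RR')^{-1/3})$ in total, by the improved form of \eqref{interp}. For equal or adjacent intervals, combine \eqref{185} with the dual of \eqref{shell} and the Christ--Kiselev lemma \cite{CK}. This bounds the operator from $L^2L^{6/5}$ to $L^{18/5}L^6$ by $R^{-1/3}(R')^{-1/9}$. H\"older's inequality in time costs $R^{2/9}$, and we sum the squares over the intervals.
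\end{proof}

Summing \eqref{shell} in $R$, we obtain for $w\in S(I)$ and $t_0\in I$
\begin{align}
\|P_AQ_Bw\|_{L^2L^6}&\lesssim\lambda_{A,B}\|P_AQ_Bw(t_0)\|_2+\lambda_{A,B}^2\|P_AQ_BLw\|_{L^2L^{6/5}},\label{block}\\
\Big\|\int_IU(-t)P_AQ_BH\dd t\Big\|_2&\lesssim\lambda_{A,B}\|P_AQ_BH\|_{L^2L^{6/5}}.\notag
\end{align}
The Littlewood--Paley theorem in $y$ gives $\|f\|_6^2\lesssim\sum_B\|Q_Bf\|_6^2$ and $\sum_B\|Q_Bf\|_{6/5}^2\lesssim\|f\|_{6/5}^2$. Therefore
\begin{gather}
\|w\|_X^2+\|w\|_S^2+\sum_A\|P_Aw\|_S^2\lesssim\|w(t_0)\|_2^2+\|Lw\|_{X^*}^2,\label{lin}\\
\Big\|\int_IU(-t)H\dd t\Big\|_2+\Lambda^{1/3}\Big\|\int_IU(-t)\Pi_\Lambda H\dd t\Big\|_2\lesssim\|H\|_{X^*}.\label{dual}
\end{gather}
Here integrals of $H$ are defined by summing those of $P_AH$. By \eqref{dual}, if $w\in S(I)$ then $U(-t)w(t)$ has limits in $L^2$ at the endpoints of $I$.

Duhamel's formula, \eqref{dual} and the Christ--Kiselev lemma give the following \emph{transfer principle}. Let $q>2$ and let $\mathcal T(t)$ be linear maps into a Banach space $\mathcal B$. If $\|\mathcal T(t)U(t)f\|_{L^q(I;\mathcal B)}\le C_0\|f\|_2$ on $\Lc$, then $\|\mathcal T(t)w(t)\|_{L^q(I;\mathcal B)}\lesssim C_0\|w\|_{S(I)}$.

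We also need the standard transversality estimate. Let $|a(\zeta,\zeta')|\le1$ be supported where $|\partial_\xi\Omega(\zeta)-\partial_\xi\Omega(\zeta')|\ge\sigma$. Then
\begin{equation}\label{trans}
\Big\|\iint e^{i(x(\xi+\xi')+y\cdot\eta+y'\cdot\eta'+t(\Omega(\zeta)+\Omega(\zeta')))}a\,\hat f(\zeta)\hat g(\zeta')\dd\zeta\dd\zeta'\Big\|_{L^2_{t,x,y,y'}}\lesssim\sigma^{-1/2}\|f\|_2\|g\|_2.
\end{equation}
This follows from Plancherel's theorem and the change of variables $(\xi,\xi')\mapsto(\xi+\xi',\Omega(\zeta)+\Omega(\zeta'))$, which is at most two-to-one on the support and has Jacobian at least $\sigma$.

The next estimates combine \eqref{trans} with the Schr\"odinger flow in $y$ at fixed $\xi$, two tools that were also used in \cite{HK}.

\begin{proposition}\label{prop nonend}
Let $w,v\in S(I)$ and $t_0\in I$.
\begin{enumerate}
\item[(i)] If $0<a<\frac12$, $0\le b\le2a$ and $\frac3p=\frac32-2a+b$, then
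\[
\|r^{-b}P_Aw\|_{L^{1/a}L^p}\lesssim A^{-a}\|P_Aw\|_S.
\]
\item[(ii)] If $N\le A/16$, then
\[
\|r^{1/3}P_Aw\,D_Nv\|_{L^3L^{3/2}}\lesssim(N/A^2)^{1/3}\|P_Aw\|_S\|v\|_S.
\]
\item[(iii)] For $\Lambda\ge8$,
\[
\|(1-\Pi_\Lambda)w\|_{Y_0}\lesssim_\Lambda\|w\|_S,\qquad
\|\Pi_\Lambda w\|_{Y_1}\lesssim\|w(t_0)\|_2+\Lambda^{-1/3}\|Lw\|_{X^*}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By the transfer principle, applied twice in (ii), we may consider free solutions with data of norm one. The factor $\Lambda^{-1/3}$ comes from using the second term of \eqref{dual} in the transfer.

(i) The case $b=0$ is an interpolation of $L^2L^6$ and $L^\infty L^2$. Next, Hardy's inequality $\||\eta|^{-2a}\hat g\|_2\lesssim\||y|^{2a}g\|_2$ on $\R^2$ and the explicit Schr\"odinger kernel give
\[
\|r^{-2a}e^{-it\xi\Delta_y}r^{-2a}\|_{L^2_y\to L^2_y}\lesssim|t\xi|^{-2a}.
\]
The case $b=2a$ follows by Plancherel's theorem in $x$ and $TT^*$. H\"older's inequality gives the other values of $b$.

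(ii) The radial Sobolev inequality gives $r^{1/2}|D_Nv(t,x,y)|\lesssim N^{1/2}\|D_Nv(t,x,\cdot)\|_{L^2_y}$. Hence \eqref{trans}, with $\sigma\sim A^2$, yields $\|r^{1/2}P_Aw\,D_Nv\|_{L^2L^2}\lesssim N^{1/2}/A$. Interpolate with the trivial bound for the product in $L^\infty L^1$.

(iii) The symbol of $D_N(1-\Pi_\Lambda)$ is supported in $|\xi|\sim_\Lambda N$, so (i) applies with $a=\frac14$, $b=0$. By \eqref{disp2}, the operator $r^{1/2}m_0(D/N)U(t)r^{-1/2}$ maps $L^1(\mathrm{d}x\dd r)$ to $L^\infty$ with norm $O((N|t|)^{-1})$. It is bounded on $L^2(\mathrm{d}x\dd r)$, so $TT^*$ gives $\|r^{1/4}D_N\Pi_\Lambda U(t)f\|_{L^4L^4}\lesssim N^{-1/4}\|D_Nf\|_2$. In both cases we sum over $N$ using $\ell^2\subset\ell^4$.
\end{proof}

\section{The Cauchy problem for \eqref{gzk}: The local theory in $L^2$}

Define
\[
\Theta(w,v)^2=\int_\R\big\|\delta_hw\,(|v|+|\tau_hv|)^{4/3}\big\|_{L^2L^{6/5}}^2\frac{\dd h}{h^2}.
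\]
For real functions we have $\delta_hF(u)=\delta_hu\int_0^1F'(u+\theta\delta_hu)\dd\theta$ and $|F'(a)-F'(b)|\lesssim|a-b|(|a|+|b|)^{1/3}$. With \eqref{besov} and H\"older's inequality, this gives
\begin{gather}
\|\partial_xF(u)\|_{X^*}\lesssim\Theta(u,u),\qquad\Theta(w,v)\lesssim\|w\|_X\|v\|_{L^\infty L^2}^{4/3},\label{nl0}\\
\|\partial_x(F(u)-F(v))\|_{X^*}\lesssim\Theta(u-v,u)+\Theta(v,u-v)^{3/4}\big(\Theta(v,u)+\Theta(v,v)\big)^{1/4}.\label{nl1}
\end{gather}
By \eqref{nl0}, a solution belongs to $S(J)$ for every compact $J$. For large data we need a version of \eqref{nl0} with a factor that is small on short intervals.

\begin{lemma}\label{lem nonlinear}
For $w,v\in S(I)$ and $\kappa\in\{0,1\}$,
\[
\Theta(w,v)\lesssim\|w\|_S\|v\|_S^{5/6}\|v\|_{Y_\kappa}^{1/2}.
\]
\end{lemma}

Write $w_A=P_Aw$ and $v_N=D_Nv$. The lemma will follow from
\begin{equation}\label{dyadic}
\big\|w_A|v_N|^{4/3}\big\|_{L^2L^{6/5}}\lesssim A^{-1/2}[A,N]^{1/24}\|w_A\|_S\|v\|_S^{5/6}\|v\|_{Y_\kappa}^{1/2}.
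\end{equation}

\subsection{Analysis of high frequencies}
Let $N>A/16$ and $\frac1p=\frac14+\frac\kappa{24}$. Since $\frac1{3+\kappa}=\frac13-\frac\kappa{12}$, H\"older's inequality bounds the left side of \eqref{dyadic} by
\[
\|r^{-\kappa/8}w_A\|_{L^{8/3}L^p}\|r^{\kappa/4}v_N\|_{L^4L^{3+\kappa}}^{1/2}\|v_N\|_{L^\infty L^2}^{5/6}.
\]
Proposition \ref{prop nonend}(i) produces the factor $A^{-3/8}N^{-1/8}=A^{-1/2}(A/N)^{1/8}$.

\subsection{Analysis of low frequencies}
Let $N\le A/16$ and $\frac1p=\frac13+\frac\kappa{12}$. Now we use the bound
\[
\|r^{1/3}w_Av_N\|_{L^3L^{3/2}}^{1/2}\|r^{-1/3-\kappa/4}w_A\|_{L^{12/5}L^p}^{1/2}\|r^{\kappa/4}v_N\|_{L^4L^{3+\kappa}}^{1/2}\|v_N\|_{L^\infty L^2}^{1/3}.
\]
Proposition \ref{prop nonend}(i) and (ii) produce the factor
\[
(N/A^2)^{1/6}A^{-5/24}N^{-1/8}=A^{-1/2}(N/A)^{1/24}.
\]
This proves \eqref{dyadic}.

\subsection{Conclusion}

\begin{proof}[Proof of Lemma \ref{lem nonlinear}]
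The map $v\mapsto\|w_A|v|^{4/3}\|_{L^2L^{6/5}}^{3/4}$ is a seminorm, so \eqref{dyadic} can be summed in $N$. Apply the result to $\delta_hw$, with $v$ and with $\tau_hv$, and use $\|\delta_hw_A\|_S\lesssim\min(1,A|h|)\|w_A\|_S$. By Schur's test and \eqref{lin},
\[
\int_\R\Big(\sum_AA^{-1/2}\min(1,A|h|)\|w_A\|_S\Big)^2\frac{\dd h}{h^2}\lesssim\sum_A\|w_A\|_S^2\lesssim\|w\|_S^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm local}]
Splitting $v$ with $\Pi_8$, we see that Lemma \ref{lem nonlinear} also holds with $Y$ in place of $Y_\kappa$. Moreover $\|v\|_Y\lesssim\|v\|_S$. If $u,v$ have $S$ norms at most $M$ and $Y$ norms at most $\eps\le1$, then \eqref{nl1} gives
\begin{equation}\label{lip}
\|\partial_x(F(u)-F(v))\|_{X^*}\lesssim_M\eps^{1/8}\|u-v\|_S.
\end{equation}

Let $\|u_0\|_2\le M$ and let $\delta=\delta(M)$ be small. Suppose $I\ni0$ and $\|U(t)u_0\|_{Y(I)}\le\delta^3$. Then $\|\partial_xF(U(t)u_0)\|_{X^*(I)}\lesssim_M\delta^{3/2}$. Consider the closed set of real $w\in S(I)$ with $w(0)=u_0$ and $\|Lw\|_{X^*}\le\delta$. Its elements have $Y$ norm $O(\delta)$. By \eqref{lin} and \eqref{lip}, the map
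\[
w\mapsto U(t)u_0+\mu\int_0^tU(t-t')\partial_xF(w(t'))\dd t'
\]
preserves this set and is a contraction on it. The hypothesis holds for $I=\R$ if $u_0$ is small. In general it holds on a short interval, uniformly for data near a given compact subset of $\Lc$.

Given two solutions in $S(I)$, divide $I$ into intervals on which their $Y$ norms are small, and apply \eqref{lin} and \eqref{lip} on each. This gives
\begin{equation}\label{stab}
\|u-v\|_{S(I)}\le C\big(\|u\|_{S(I)}+\|v\|_{S(I)}\big)\,\|u(t_0)-v(t_0)\|_2,\qquad t_0\in I,
\end{equation}
for a nondecreasing function $C(\cdot)$. Existence, uniqueness, (i) and (iii) follow.

For the mass, regularizing with $Q_{\le B}$ and letting $B\to\infty$ shows that
\[
\|u(t_2)\|_2^2-\|u(t_1)\|_2^2=2\mu\int_{t_1}^{t_2}\sum_A\la P_Au,\tilde P_A\partial_xF(u)\ra\dd t.
\]
By the fixed time versions of \eqref{nl0} and \eqref{nl1}, the integrand is a continuous function of $f=u(t)$ for the norm $\|f\|_2+(\sum_AA\|P_Af\|_6^2)^{1/2}$. Schwartz functions are dense for this norm, and for them the integrand is $\int f\partial_xF(f)=0$. So the mass is constant.

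Under the hypothesis of (ii), \eqref{nl0} now gives $u\in S([0,T_+))$. Thus $U(-t)u(t)$ converges as $t\to T_+$, and maximality forces $T_+=\infty$.
\end{proof}

\section{The Cauchy problem for \eqref{gzk}: A Morawetz estimate}

\subsection{A nonlocal multiplier}
In this subsection functions are real and radial on $\R^2$. For $\nu\ge1$ let $\beta_\nu(\tau)=\frac12(\nu^2-\frac14)\sgn(\tau)e^{-\nu|\tau|}$ and
\begin{equation}\label{Anu}
\cA_\nu f(r)=f'(r)+\frac{f(r)}{2r}+\frac1r\int_\R\beta_\nu(\tau)e^{-\tau/2}f(re^{-\tau})\dd\tau.
\end{equation}
The normalization gives $\int\beta_\nu e^{-\tau/2}\dd\tau=-\frac12$, so $\cA_\nu$ annihilates constants. Our multiplier is
\[
\cA=\tfrac1{25}\big(42\cA_1-18\cA_{3/2}+\cA_3\big).
\]
The coefficients add up to one, so $\cA$ has the form \eqref{Anu} with kernel
\[
\beta(\tau)=\tfrac1{200}\sgn(\tau)\,e^{-|\tau|}\big(126-144e^{-|\tau|/2}+35e^{-2|\tau|}\big).
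\]
The polynomial $126-144s+35s^4$ decreases on $[0,1]$ to the value $17$. Hence $\beta(\tau)>0$ for $\tau>0$.

\begin{lemma}\label{lem A}
The operator $\cA$ is antisymmetric, and for radial Schwartz functions $f,g$ on $\R^2$:
\begin{enumerate}
\item[(a)] $\|\cA f\|_p\lesssim\|\nabla f\|_p$ for $p\in\{6/5,2\}$;
\item[(b)] $\la\cA f,-\Delta f\ra\ge0$;
\item[(c)] $\la\cA f,F(f)\ra\gtrsim\int|f|^{10/3}r^{-1}\dd y$;
\item[(d)] $|\la\cA Q_Bf,Q_{B'}g\ra|\lesssim(BB')^{1/2}[B,B']^{1/6}\|Q_Bf\|_6\|Q_{B'}g\|_{6/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\partial_r+\frac1{2r}$ is antisymmetric. The integral part of $\cA$ has bilinear form
\begin{equation}\label{form}
2\pi\int_0^\infty\!\!\int_0^\infty\beta\big(\log(r/r')\big)(rr')^{-1/2}f(r')g(r)\dd r\dd r',
\end{equation}
which is antisymmetric because $\beta$ is odd.

(a) Integration by parts in \eqref{Anu} gives
\begin{equation}\label{hardy}
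\cA_\nu f(r)=f'(r)-\frac{2\nu-1}4\int_0^r\Big(\frac sr\Big)^{\nu+\frac32}f'(s)\frac{\dd s}s-\frac{2\nu+1}4\int_r^\infty\Big(\frac rs\Big)^{\nu-\frac32}f'(s)\frac{\dd s}s.
\end{equation}
By Minkowski's inequality, both integral operators are bounded on $L^p(r\dd r)$ for $1\le p<4$.

(b) Put $r=e^\sigma$ and $q(\sigma)=r^{1/2}f'(r)$, which decays exponentially at $\pm\infty$. By \eqref{hardy}, $\cA_\nu f=r^{-1/2}(q-k*q)$, where
\[
k(\tau)=\tfrac{2\nu-1}4e^{-(\nu+1)\tau}\ \ (\tau>0),\qquad k(\tau)=\tfrac{2\nu+1}4e^{(\nu-1)\tau}\ \ (\tau<0).
\]
Also $r\Delta f\dd r=r^{1/2}(q'+q/2)\dd\sigma$. Therefore
\[
\frac1{2\pi}\la\cA_\nu f,-\Delta f\ra=-\frac12\int q^2+\int\big((\tfrac12k-k')*q\big)\,q.
\]
The jump of $k$ at the origin is $-\frac12$, and its contribution cancels the first term. Taking the even part of the remaining kernel, we are left with $\int(K_\nu*q)q$, where
\[
K_\nu(\tau)=\tfrac1{16}\big((2\nu+3)(2\nu-1)e^{-(\nu+1)|\tau|}-(2\nu-3)(2\nu+1)e^{-(\nu-1)|\tau|}\big).
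\]
For $\cA$ the kernel is thus
\[
\tfrac9{400}\big(14+21e^{-2|\tau|}-24e^{-5|\tau|/2}+5e^{-4|\tau|}\big).
\]
The constant contributes a positive multiple of $(\int q)^2$. The other three terms in the bracket have Fourier transform
\[
\frac{84}{4+s^2}-\frac{120}{\frac{25}4+s^2}+\frac{40}{16+s^2}=\frac{4s^4-121s^2+1720}{(4+s^2)(\frac{25}4+s^2)(16+s^2)},
\]
which is positive because $121^2<16\cdot1720$.

(c) We have $|aF(b)-bF(a)|\le k_0(|a|^{10/3}+|b|^{10/3})$, where
\[
k_0=\max_{0\le s\le1}\frac{s-s^{7/3}}{1+s^{10/3}}<\frac5{18}.
\]
To check the last inequality, consider the convex function $\ell(s)=5+5s^{10/3}+18s^{7/3}-18s$. At $s_0=(31/40)^3$ its value and derivative are rational, and satisfy $\ell(s_0)>0.034$ and $-0.05<\ell'(s_0)<0$. Since $1-s_0<0.54$, the tangent line at $s_0$ is positive on $[0,1]$, and so is $\ell$.

The local part of $\cA$ contributes $(\frac12-\frac3{10})\int|f|^{10/3}r^{-1}\dd y$ to $\la\cA f,F(f)\ra$. In \eqref{form} take $g=F(f)$ and replace $f(r')F(f(r))$ by its antisymmetric part. The result is at most
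\[
k_0\int_\R|\beta(\tau)|e^{-\tau/2}\dd\tau\int|f|^{10/3}r^{-1}\dd y
\]
in absolute value. Since $|\beta|=\sgn(\tau)\beta$ and $\int\sgn(\tau)\beta_\nu e^{-\tau/2}\dd\tau=\nu$, the first integral equals $\frac1{25}(42-27+3)=\frac{18}{25}$. Finally $\frac{18}{25}k_0<\frac15$.

(d) If $B\ge B'$, use antisymmetry and (a) with $p=6/5$. If $B<B'$, rescale so that $B=1$, and let $f_1=Q_1f$ have $L^6$ norm one. Then $|f_1|+|f_1'|\lesssim1$. Since $\cA$ annihilates constants, for $r\le1$ we have
\[
|\cA f_1(r)|\lesssim1+r^{-1}\int_\R e^{-|\tau|-\tau/2}\min(1,r+re^{-\tau})\dd\tau\lesssim r^{-1/2}.
\]
So $\cA f_1$ is bounded in $L^3(r\le1)$. It is bounded in $L^6(r\ge1)$ by \eqref{Anu} and Minkowski's inequality. We conclude with Bernstein's inequality $\|Q_{B'}g\|_{3/2}\lesssim(B')^{1/3}\|Q_{B'}g\|_{6/5}$.
\end{proof}

By density, (a), (b) and (d) extend to the natural spaces. We use (c) in the following form: if $f\in L^2(\R^2)$ is radial and $\sum_BB\|Q_Bf\|_6^2<\infty$, then
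\begin{equation}\label{coercive}
\sum_{B,B'}\la\cA Q_Bf,Q_{B'}F(f)\ra\gtrsim\int\frac{|f|^{10/3}}r\dd y.
\end{equation}
Indeed, the proof of \eqref{nl0} and \eqref{nl1}, with differences in $y$, shows that $F$ is continuous from $L^2\cap\dot B^{1/2}_{6,2}$ to $\dot B^{1/2}_{6/5,2}$. By (d) the left side of \eqref{coercive} is continuous on the former space. We then approximate by Schwartz functions and use Fatou's lemma.

\subsection{An a priori bound}
The functional $\la\cA u,\partial_x^{-1}u\ra$ is not bounded on $L^2$, because of the frequencies $\rho\gg|\xi|$. We remove the free evolution of these frequencies and truncate what remains.

\begin{proposition}\label{prop morawetz}
Let $\mu=1$, and let $J=[t_0,t_1]$ be the union of consecutive intervals $I_1,\dots,I_K$. Let $u$ be a solution on $J$ with $\|u(t_0)\|_2\le M$ and $\|Lu\|_{X^*(I_j)}\le E$ for all $j$. Put $w=u-U(t-t_0)\Pi_8u(t_0)$. Then, with constants depending only on $M$ and $E$,
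\begin{equation}\label{mor}
\|\partial_x(F(u)-F(w))\|_{X^*(J)}^2\lesssim K^{13/16},\qquad
\int_J\int_{\R^3}\frac{|w|^{10/3}}r\dd z\dd t\lesssim K^{95/96}.
\end{equation}
\end{proposition}

\begin{proof}
The free solution $\ell=u-w$ is bounded in $X(\R)\cap Y_1(\R)$. By \eqref{nl0}, \eqref{nl1} and Lemma \ref{lem nonlinear},
\[
\|\partial_x(F(u)-F(w))\|_{X^*(I_j)}\lesssim\|\ell\|_{X(I_j)}+\|\ell\|_{Y_1(I_j)}^{3/8}.
\]
Squaring and summing with H\"older's inequality gives the first bound.

Let $c_A=\|P_Au(t_0)\|_2+A^{-1/2}\|P_ALu\|_{L^2L^{6/5}}$, with time norms over $J$. Then $\sum c_A^2\lesssim K$. We have $Lw=Lu$, and $P_AQ_Bw(t_0)=0$ unless $B\lesssim A$. So \eqref{block} gives
\begin{equation}\label{wAB}
B^{1/2}\|P_AQ_Bw\|_{L^2L^6}\lesssim[A,B]^{1/6}c_A.
\end{equation}
Hence $\sum_BB\|Q_Bw\|^2_{L^2L^6}\lesssim K$. By \eqref{nl0} with differences in $y$, the numbers $e_B=B^{1/2}\|Q_BF(w)\|_{L^2L^{6/5}}$ also satisfy $\sum e_B^2\lesssim K$.

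Fix $\Lambda\ge1$ and set
\[
f_A=P_A^{1/2}Q_{\le\Lambda A}w,\qquad Z_A(t)=\la\cA f_A,\partial_x^{-1}f_A\ra,
\]
where $\cA$ acts in $y$. Lemma \ref{lem A}(a) gives $\sum_A|Z_A(t)|\lesssim\Lambda$. The function $f_A$ has compact frequency support and $\partial_tf_A\in L^2L^2$, so we may differentiate:
\[
\tfrac12Z_A'=\la\cA f_A,-\partial_x^2f_A\ra+\la\cA f_A,-\Delta_yf_A\ra+\la\cA P_AQ_{\le\Lambda A}w,\tilde P_AQ_{\le\Lambda A}F(u)\ra.
\]
The first term vanishes by antisymmetry, and the second is nonnegative by Lemma \ref{lem A}(b). Therefore
\[
\sum_A\sum_{B,B'\le\Lambda A}\int_J\la\cA P_AQ_Bw,\tilde P_AQ_{B'}F(u)\ra\dd t\le C\Lambda.
\]

We modify the left side twice. Each error is estimated by Lemma \ref{lem A}(d), H\"older's inequality in $(t,x)$ and \eqref{wAB}, which also show that the sums converge absolutely. First replace $F(u)$ by $F(w)$. The error is
\[
\lesssim\Lambda^{1/2}\sum_Ac_AA^{1/2}\|\tilde P_A(F(u)-F(w))\|_{L^2L^{6/5}}\lesssim\Lambda^{1/2}K^{29/32}.
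\]
The projection $\tilde P_A$ may now be dropped. Next remove the restriction on $B,B'$. If $\max(B,B')>\Lambda A$ then $[A,B][B,B']\le\Lambda^{-1}$, so the error is
\[
\lesssim\Lambda^{-1/12}\sum_{A,B,B'}[A,B]^{1/12}[B,B']^{1/12}c_Ae_{B'}\lesssim\Lambda^{-1/12}K.
\]
Now sum in $A$ and apply \eqref{coercive} to $w(t,x,\cdot)$, which is admissible for almost every $(t,x)$. We obtain
\[
\int_J\int\frac{|w|^{10/3}}r\lesssim\Lambda+\Lambda^{1/2}K^{29/32}+\Lambda^{-1/12}K.
\]
Choose $\Lambda\sim K^{1/8}$.
\end{proof}

\section{Global existence and scattering in $L^2$}

\subsection{Concentration on wave packets}
A \emph{frame} is a unitary operator on the complex space $\Lc$ of the form
\[
G\gamma=U(-t_*)\Big[B^{3/2}e^{i\omega B(x-x_*)}\gamma\big(B(x-x_*),By\big)\Big],
\]
with $B\in2^\Z$, $\omega\ge0$ and $t_*,x_*\in\R$. We call $\omega$ its \emph{carrier}. The symmetries of \eqref{gzk} reduce any frame to multiplication by $e^{i\omega x}$. A \emph{test function} is a $\gamma\in\Lc$ with $\hat\gamma\in C_c^\infty$.

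\begin{lemma}\label{lem inverse}
Given $\delta>0$ and $\Lambda\ge8$, there are $c>0$ and a finite set $\Gamma$ of test functions of norm one with the following property. If $f\in\Lc$ is real, $\|f\|_2\le1$ and $\|(1-\Pi_\Lambda)U(t)f\|_{Y_0(\R)}\ge\delta$, then $|\la f,G\gamma\ra|\ge c$ for some frame $G$ and some $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Constants may depend on $\delta$ and $\Lambda$. The numbers $N^{1/4}\|D_N(1-\Pi_\Lambda)U(t)f\|_{L^4L^3}$ are bounded in $\ell^2$ and bounded below in $\ell^4$, so one of them is $\gtrsim1$. Only $O(1)$ of the terms in $1-\Pi_\Lambda=\sum_AP_AQ_{\le\Lambda A}$ contribute to it. After rescaling, and since $f$ is real, we may assume
\[
\Big\|\sum_{B\le\Lambda}v_B\Big\|_{L^4L^3}\gtrsim1,\qquad v_B=P^+Q_BU(t)f,
\]
where $P^+$ is the part of $P_1$ with $\xi>0$.

\emph{Selection of $B$.} For every $R\in2^\Z$,
\[
\|v_B\|_{L^4L^3(R\le r<2R)}\lesssim[BR,1]^{1/18}\|Q_Bf\|_2.
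\]
For $BR\ge1$ this is \eqref{shell} interpolated with $L^\infty L^2$. For $BR<1$ it follows from the H\"older and Bernstein inequalities in $y$. Let $a_R$ be the sum of the left side over $B$. Then $\|a\|_{\ell^2}\lesssim1$, while $\|a\|_{\ell^3}\gtrsim1$ by Minkowski's inequality. So some $a_R\gtrsim1$, and for some $B\sim1/R$ the function $v=v_B$ satisfies
\[
1\lesssim\|v\|_{L^4L^3(r\sim R)}\le\|v\|_{L^4L^4}^{2/3}\|v\|_{L^4L^2(r\sim R)}^{1/3}\lesssim\|v\|_{L^4L^4}^{2/3}R^{1/6}.
\]
The last step is Proposition \ref{prop nonend}(i) with $a=\frac14$, $b=\frac12$. Thus $\|v^2\|_{L^2L^2}\gtrsim B^{1/2}$.

\emph{Selection of the carrier.} Write $v=\sum_{k\ge0}v^k$, using a smooth partition of unity $\vartheta(\xi/B-k)$ with $\vartheta\ge0$ supported in $[-1,1]$. If $|k-l|>k_1$ and $k_1$ is large, the frequencies of $v^k$ and $v^l$ satisfy
\[
|\partial_\xi\Omega(\zeta)-\partial_\xi\Omega(\zeta')|\ge3|\xi-\xi'|-4B^2\ge k_1B.
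\]
By \eqref{trans} and Bernstein's inequality in $y'$, the sum of the corresponding products has $L^2L^2$ norm $O(B(k_1B)^{-1/2})$. Fix $k_1$ so large that this is negligible. The remaining products are almost orthogonal in $\xi$, whence $\sum_k\|v^k\|_{L^4L^4}^4\gtrsim B$.

Bernstein's inequality and the $L^4L^3$ estimate give $\|v^k\|_{L^4L^4}\lesssim B^{1/4}\|v^k(0)\|_2$. So $\|v^k\|_{L^4L^4}\gtrsim B^{1/4}$ for some $k$. Since $\|v^k\|_{L^{10/3}L^{10/3}}\lesssim1$, there is a point with $|v^k(t_*,x_*,y_*)|\gtrsim B^{3/2}$.

This value equals $B^{3/2}\la f,G\gamma\ra$, where $G$ has parameters $(B,k,t_*,x_*)$ and $\hat\gamma$ is a constant times
\[
J_0(B|y_*|\rho)\,\varphi(\rho)\,\vartheta(\xi)\,(1_{(0,\infty)}\varphi)\big(B(\xi+k)\big).
\]
As $\|\gamma\|_2\lesssim\la B|y_*|\ra^{-1/2}$, we have $B|y_*|\lesssim1$. Thus $\gamma$ lies in a fixed precompact subset of $L^2$. Take a finite net of it and normalize.
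\end{proof}

\begin{lemma}\label{lem bubble}
For each $M\ge1$ there are $E,c>0$ and a finite set $\Gamma$ of test functions of norm one with the following property. Let $u$ be a solution on a compact interval $I$, with $\|u\|_{L^\infty L^2}\le M$ and $\|Lu\|_{X^*(I)}=E$. Then there are $t',t''\in I$, a frame $G$ and $\gamma\in\Gamma$ such that
\begin{equation}\label{bubble}
|\la U(-t'')u(t'')-U(-t')u(t'),G\gamma\ra|\ge c.
\end{equation}
\end{lemma}

\begin{proof}
Let $t'$ be the left endpoint of $I$, and write $u=\ell+d$ with $\ell=U(t-t')u(t')$. Set
\[
\sigma=\|(1-\Pi_\Lambda)d\|_{Y_0(I)}+\|\Pi_\Lambda d\|_{Y_1(I)}.
\]
For an interval $I'\subset I$ let $a=\|Lu\|_{X^*(I')}$. By \eqref{nl0} and Lemma \ref{lem nonlinear},
\[
a\le C(M+a)\big(M^{5/6}\|\ell\|_{Y(I')}^{1/2}+(M+E)^{5/6}\sigma^{1/2}\big),
\]
with $C$ independent of $\Lambda$. Divide $I$ into at most $n_0=n_0(M)$ intervals on which $CM^{5/6}\|\ell\|_Y^{1/2}\le\frac14$, and take $E=2M\sqrt{n_0}$. If $C(M+E)^{5/6}\sigma^{1/2}\le\frac14$, then $a\le M$ on each of them. This gives $E^2\le n_0M^2$, which is false. Hence $\sigma\gtrsim_M1$ for every $\Lambda$.

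By Proposition \ref{prop nonend}(iii), $\|\Pi_\Lambda d\|_{Y_1}\lesssim\Lambda^{-1/3}E$. So for a large $\Lambda=\Lambda(M)$ we have $\|(1-\Pi_\Lambda)d\|_{Y_0(I)}\gtrsim_M1$.

Now divide $I$ into $n$ intervals $[t_k,t_{k+1}]$ on which $\|Lu\|_{X^*}=E/\sqrt n$. On each, replace $d$ by $U(t-t_k)d(t_k)$. The fourth power of the total error in $\|(1-\Pi_\Lambda)\cdot\|_{Y_0}$ is $O_M(1/n)$. For a large $n=n(M)$ there is therefore a $k$ with
\[
\|(1-\Pi_\Lambda)U(t-t_k)d(t_k)\|_{Y_0(\R)}\gtrsim_M1.
\]
Apply Lemma \ref{lem inverse} to $U(-t_k)d(t_k)/(2M)$, and take $t''=t_k$.
\end{proof}

From now on $\mu=1$. Fix $M$, and take $E,c,\Gamma$ from Lemma \ref{lem bubble}. A \emph{unit interval} of a solution with $\|u\|_{L^\infty L^2}\le M$ is a compact interval on which $\|Lu\|_{X^*}=E$. We attach to each unit interval a frame satisfying \eqref{bubble}. Our goal is to show that the number of consecutive unit intervals is bounded in terms of $M$. We suppose that it is not.

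\begin{lemma}\label{lem select}
Under this assumption, for every dyadic $n\ge2$ there is a solution $u_n$ with consecutive unit intervals $I_n^1,\dots,I_n^n$, whose frames $G_n^j$ have carriers at least $n^4$, and such that
\begin{equation}\label{small}
\|\Pi_{n^3}u_n\|_{Y_1(I_n^1\cup\dots\cup I_n^n)}\lesssim_Mn^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Take a solution with $K$ consecutive unit intervals $I_j$, and let $w$ be as in Proposition \ref{prop morawetz}. Suppose that the frame of $I_j$ has carrier $\omega\le n^4$ and that $\|\partial_x(F(u)-F(w))\|_{X^*(I_j)}\le\eps$, where $\eps=\eps(M)$ is small. After applying the symmetries, \eqref{bubble} reads
\[
\Big|\int_{t'}^{t''}\la\partial_xF(u),U(t)g\ra\dd t\Big|\ge c,\qquad g=e^{i\omega x}\gamma.
\]
The possible $g$ form a compact subset of $\Lc$. So $\|U(t)g\|_{X(|t|\ge T)}$ is uniformly small for a large $T=T(n,M)$. By the duality of $X$ and $X^*$, we may restrict to $|t|\le T$ and replace $u$ by $w$, at a cost of at most $c/2$. Thus
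\[
\frac c2\le\int_{I_j\cap[-T,T]}\int|w|^{7/3}|\partial_xU(t)g|\lesssim_{n,M}\Big(\int_{I_j}\int\frac{|w|^{10/3}}r\Big)^{7/10}.
\]
The last integral is scale invariant. By the two bounds in \eqref{mor}, only $O_{n,M}(K^{95/96})$ of the intervals can have carrier at most $n^4$.

For $K$ large there are therefore $n^2$ consecutive unit intervals with larger carriers. On their union, Proposition \ref{prop nonend}(iii) gives $\|\Pi_{n^3}u\|_{Y_1}\lesssim M+n^{-1}\cdot nE$. Split them into $n$ groups of $n$ consecutive intervals. One group satisfies \eqref{small}.
\end{proof}

\subsection{The auxiliary problem}
We use the following result.

\begin{theorem}[Dodson \cite{D1}]\label{thm dodson}
For every $\psi_0\in L^2(\R^3)$, the equation $i\partial_s\psi+\Delta\psi=|\psi|^{4/3}\psi$ has a solution $\psi\in C(\R;L^2)\cap L^{10/3}(\R\times\R^3)$ with $\psi(0)=\psi_0$, and $e^{-is\Delta}\psi(s)$ converges in $L^2$ as $s\to\pm\infty$.
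\end{theorem}

By the local theory \cite{CW}, solutions in $C_sL^2\cap L^{10/3}_{s,z}$ on any interval are unique and conserve the mass. After time reversal and rescaling, all of this applies to
\begin{equation}\label{nls}
-i\partial_s\psi+(3\partial_x^2+\Delta_y)\psi=c_1|\psi|^{4/3}\psi,\qquad
c_1=\frac1{2\pi}\int_0^{2\pi}F(2\cos\theta)\cos\theta\dd\theta>0.
\end{equation}
The linear group $W(s)$ of \eqref{nls} has symbol $e^{is(3\xi^2+\rho^2)}$.

Let $u_n$ be as in Lemma \ref{lem select}, and fix an index $i$. If $G_n^i$ has parameters $(B,\omega,t_*,x_*)$, we use the time variable $s=\omega B^3(t-t_*)$ and put
\[
g_n(s)=(G_n^i)^*U(-t)u_n(t).
\]
In this variable $I_n^j$ becomes $[s_n^{j-1},s_n^j]$. Along a subsequence, $s_n^j\to s^j\in[-\infty,\infty]$ for every $j\ge0$.

\begin{proposition}\label{prop limit}
There is a strongly continuous curve $g:[-\infty,\infty]\to\Lc$, of constant norm at least $c/2$, with the following property along a subsequence. For each $j$, if $s_n\in[s_n^0,s_n^j]$ and $s_n\to s$, then $g_n(s_n)\rightharpoonup g(s)$.
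\end{proposition}

\begin{proof}
By the symmetries we may assume $G_n^i=e^{i\omega x}$, with $\omega=\omega_n\ge n^4$. Fix $j\ge i$ and work on $[s_n^0,s_n^j]$, where the $S$ norm of $u_n$ is bounded. Set
\[
v_n(s,x,y)=u_n(s/\omega,x-3\omega s,y),\qquad\theta=\omega x-2\omega^2s,\qquad\psi_n=e^{-i\theta}v_n.
\]
Then $\partial_sv_n=i\Phi(D)v_n+\omega^{-1}\partial_xF(v_n)$, where $\Phi=\Omega/\omega-3\omega\xi$. Moreover $\psi_n=W_n(s)g_n$, where $W_n(s)$ has symbol $\exp(is(3\xi^2+\rho^2+\xi|\zeta|^2/\omega))$. By stationary phase,
\begin{equation}\label{decay}
\|W_n(s)\gamma\|_6\lesssim\la s\ra^{-1}
\end{equation}
for $n$ large, uniformly for $\hat\gamma$ in a bounded subset of $C_c^\infty$.

\emph{Step 1: the weak limit.} Let $h=\pi/\omega$ and
\[
H_n=e^{-i\theta}\delta_hF(v_n)=-(1+\tau_h)\big(e^{-i\theta}F(v_n)\big).
\]
By \eqref{besov}, $H_n$ is bounded in $L^2_sL^{6/5}$. For a test function $\gamma$ and $n$ large,
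\begin{equation}\label{weakeq}
\partial_s\la g_n,\gamma\ra=\la H_n,b_n(D)^*W_n(s)\gamma\ra,\qquad b_n(\xi)=-\frac{i(1+\xi/\omega)}{1+e^{ih\xi}}.
\end{equation}
Here $b_n\to-i/2$ smoothly on compact sets. By \eqref{decay},
\[
|\la g_n(s)-g_n(s'),\gamma\ra|\lesssim_{\gamma,j}|\arctan s-\arctan s'|^{1/2}.
\]
Extend $g_n$ by constants outside $[s_n^0,s_n^j]$. By the Arzel\`a--Ascoli theorem, a subsequence converges weakly in $L^2$, uniformly on $[-\infty,\infty]$, to a weakly continuous curve $\tilde g$. We may assume that the test function attached to $I_n^i$ does not depend on $n$. Then \eqref{bubble} shows that two values of $\tilde g$ on $[s^{i-1},s^i]$ differ by at least $c$ in norm. In particular $s^0<s^j$.

Put $\psi=W(s)\tilde g$ on $(s^0,s^j)$, so that $\psi_n(s)\rightharpoonup\psi(s)$. For fixed $R$ and large $n$, the function $D_{\le R}\psi_n$ only involves the frequencies $|\xi|\sim\omega$ of $u_n$. Hence $\|D_{\le R}\psi_n\|_{L^2_sL^6}\lesssim\|u_n\|_X$. It follows that $\psi\in L^\infty L^2\cap L^2L^6\subset L^{10/3}_{s,z}$.

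\emph{Step 2: local compactness.} We claim that for every compact $\mathcal K\subset(s^0,s^j)\times\R^3$,
\begin{equation}\label{strong}
v_n-2\re(e^{i\theta}\psi)\to0\quad\text{in }L^2(\mathcal K).
\end{equation}
For $R\ge1$ decompose
\[
v_n=2\re(e^{i\theta}D_{\le R}\psi_n)+\sum_{N\ge\omega/4}D_N\Pi_{n^3}v_n+m_n(D)v_n,
\]
which defines a uniformly bounded symbol $m_n$. In the first term, $D_{\le R}\psi_n\to D_{\le R}\psi$ pointwise and boundedly. By \eqref{small}, the second term times $r^{1/4}$ tends to zero in $L^4_{s,z}$. Since $r^{-1/4}\in L^4_{\rm loc}$, the second term tends to zero in $L^2(\mathcal K)$.

For $n$ large, $m_n$ vanishes on the balls of radius $R$ about $(\pm\omega,0)$. It also vanishes on $\{|\xi|\le R,\ \rho\ge\omega\}$, because $\omega\ge n^4\ge4n^3R$. We have
\[
\nabla\Phi=\omega^{-1}\big(3\xi^2+\rho^2-3\omega^2,\ 2\xi\eta\big).
\]
Suppose $|\nabla\Phi|\le R/4$, with $n$ large. If $|\xi|\ge\omega/2$, then $\rho\le R/4$ and $||\xi|-\omega|\le R/4$. If $|\xi|<\omega/2$, then $\rho\ge\omega$ and $|\xi|\le R$. Hence $|\nabla\Phi|>R/4$ wherever $m_n\ne0$.

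Split this set into three parts, on each of which one partial derivative of $\Phi$ is $\gtrsim R$ in size. On each part take $\Phi$ as a new variable in place of that coordinate, and apply Plancherel's theorem. This is the usual proof of local smoothing, and for every ball $\mathcal O\subset\R^3$ it gives
\[
\|e^{is\Phi(D)}m_n(D)f\|_{L^2(\R\times\mathcal O)}\lesssim_{\mathcal O}R^{-1/2}\|f\|_2.
\]
Interpolating with $L^\infty L^2$ and using the transfer principle, we get $\|m_n(D)v_n\|_{L^4_sL^2(\mathcal O)}\lesssim R^{-1/4}$. Letting $n\to\infty$ and then $R\to\infty$ proves \eqref{strong}.

\emph{Step 3: the limit equation.} Since $\tau_he^{i\theta}=-e^{i\theta}$ and $F$ is odd, \eqref{strong} shows that
\[
H_n+2e^{-i\theta}F\big(2\re(e^{i\theta}\psi)\big)\to0
\]
locally in measure. Both terms are bounded in $L^{6/5}_{\rm loc}$, so the convergence holds in $L^1_{\rm loc}$. Expand $F(2\re(e^{i\theta}\psi))$ in its absolutely convergent Fourier series in $\theta$. The coefficient of $e^{i\theta}$ is $c_1|\psi|^{4/3}\psi$. By the Riemann--Lebesgue lemma, $H_n\to-2c_1|\psi|^{4/3}\psi$ in distributions, and hence weakly in $L^2L^{6/5}$ on compact time intervals.

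Passing to the limit in \eqref{weakeq}, we find that $\psi$ satisfies the Duhamel formula for \eqref{nls}. As $\psi\in L^{10/3}_{s,z}$, the Strichartz estimates show that it is strongly continuous. It is therefore the restriction of a global solution given by Theorem \ref{thm dodson}.

A diagonal argument treats all $j$ at once, and by uniqueness the global solution $\psi$ does not depend on $j$. Let $g(s)=W(-s)\psi(s)$, extended to $s=\pm\infty$ by scattering. For each $j$ it agrees with $\tilde g$ on $(s^0,s^j)$, and at the endpoints by weak continuity. Its norm is constant, and is at least $c/2$ by Step 1.
\end{proof}

\subsection{Proof of Theorem \ref{thm global}}
Pass to a subsequence along which Proposition \ref{prop limit} holds for every $i$, with limit curve $g^i$. We may also assume that the test function $\gamma^j$ attached to $I_n^j$ is independent of $n$, and that $(G_n^i)^*G_n^j$ converges in the weak operator topology for all $i,j$. Call $i$ and $j$ \emph{linked} if this limit is nonzero. The relation is symmetric.

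\medskip
\noindent\emph{Claim: each index $i$ is linked to only finitely many $j$.}

Normalize $G_n^i=e^{i\omega x}$. Let $j$ be linked to $i$, and let $(B,\omega',t_*,x_*)$ be the parameters of $G_n^j$. For some test functions, $\la G_n^j\gamma',G_n^i\gamma\ra$ has a nonzero limit. On the Fourier side this product is $O([B,1]^{3/2})$, and it vanishes unless $|B\omega'-\omega|\lesssim1+B$. So along a subsequence $B$ is constant and $B\omega'-\omega$ converges. We can then write
\[
(G_n^i)^*G_n^j\gamma'=e^{i\alpha_n}\tau_{x_n}W_n(-\omega t_*)\big[e^{i(B\omega'-\omega)x}B^{3/2}\gamma'(B\,\cdot)\big]
\]
with real $\alpha_n,x_n$. By \eqref{decay}, $\omega t_*$ must be bounded, and then $x_n$ must be bounded too. Hence $(G_n^i)^*G_n^j$ converges strongly along a further subsequence.

We may therefore pass to the limit in \eqref{bubble} for the interval $I_n^j$. In the time variable of the frame $i$, we find $s',s''\in[s^{j-1},s^j]$ with
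\[
\|g^i(s'')-g^i(s')\|_2\ge c.
\]
The intervals $[s^{j-1},s^j]$ do not overlap, and $g^i$ is continuous on the compact space $[-\infty,\infty]$. So this can happen for only finitely many $j$, which proves the claim.

\medskip
By the claim, there is an infinite set $\mathcal I$ of indices, no two of which are linked. Let $f_n$ be the value of $U(-t)u_n(t)$ at the left endpoint of $I_n^1$. By Proposition \ref{prop limit}, $(G_n^i)^*f_n$ converges weakly to some $h^i$ with $\|h^i\|_2\ge c/2$. The vectors $G_n^ih^i$, $i\in\mathcal I$, are asymptotically orthogonal, and $\la f_n,G_n^ih^i\ra\to\|h^i\|_2^2$. For every finite $\mathcal I'\subset\mathcal I$ it follows that
\[
0\le\limsup_n\Big\|f_n-\sum_{i\in\mathcal I'}G_n^ih^i\Big\|_2^2\le M^2-\frac{c^2}4\,\#\mathcal I'.
\]
This is impossible.

Hence the number of consecutive unit intervals is bounded in terms of $M$. So $\|Lu\|_{X^*(J)}\le C(M)$ for every solution with $\|u_0\|_2\le M$ and every compact interval $J$ in its lifespan. By \eqref{lin} and Theorem \ref{thm local}(ii), the solution is global, it is bounded in $S(\R)\cap X(\R)$ in terms of $M$, and it scatters.

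Finally, \eqref{stab} with $I=\R$ compares $\|u(t)-v(t)\|_2$ at any two times. Letting one of them tend to $\pm\infty$ shows that $u_0\mapsto u_\pm$ is bi-Lipschitz on bounded sets. Given a real $u_+\in\Lc$, the norm $\|U(t)u_+\|_{Y([T,\infty))}$ is small for $T$ large. The contraction of Section 3, with the Duhamel integral taken from $+\infty$, gives a solution on $[T,\infty)$ that scatters to $u_+$. This solution is global by what we have proved, so $u_0\mapsto u_+$ is onto. The same argument applies to $u_-$. \qed

\end{document}
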